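# Classification of ancient solutions to the obstacle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eberle, Figalli and Weiss classified the nonnegative global solutions of $\Delta u=\chi_{\{u>0\}}$. We extend their theorem, in every dimension, to ancient solutions of $\Delta u-\partial_tu=\chi_{\{u>0\}}$. Every ancient solution that is nonincreasing in time, or has subexponential growth at one time, is explicit, and its contact set is a convex quadric region in space-time. The growth condition is sharp. With no growth condition, we show that all ancient solutions are convex in space-time, and we parametrize those that decrease somewhere in time. The method also classifies the contact sets of global solutions to the thin obstacle problem with quadratic growth.

## 1. Introduction

Let $n\ge1$, $0<T\le\infty$, $D=\mathbb R^n\times(-\infty,T)$ and $H=\Delta-\partial_t$. An *ancient solution* is a continuous function $u:D\to[0,\infty)$ with
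$$Hu=\chi_{\{u>0\}}$$
in the sense of distributions. Its *contact set* is $K=\{u=0\}$.

### Known results

**Time-independent solutions.** Eberle, Figalli and Weiss [EFW] proved that if $\partial_tu\equiv0$, a contact set with nonempty interior is $\mathbb R^n$, a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid. This completed the work of Dive, Lewy, DiBenedetto–Friedman and Friedman–Sakai [FS] on compact contact sets, of Sakai [Sa] for $n=2$, and of Eberle–Shahgholian–Weiss [ESW] for $n\ge6$. Later work gives another proof in the plane [SW] and asymptotics in exterior domains [ESWS].

**Time-dependent solutions.** Caffarelli, Petrosyan and Shahgholian [CPS] proved that ancient solutions with $u\le C(1+|x|^2+|t|)$ satisfy $D_x^2u\ge0$ and $\partial_tu\le0$. They also classified the solutions that are parabolically homogeneous for $t<0$.

Solutions with $\partial_tu\le0$ describe the supercooled Stefan problem (see [EKM]). The classical examples are the growing ellipsoids of Frank and Ham [Ha] and the travelling paraboloids of Ivantsov [Iv] and Horvay–Cahn [HC]. To our knowledge, it was not known whether other shapes occur, even under quadratic growth.

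**The thin obstacle problem.** Eberle and Yu [EY] proved that *compact* contact sets of global solutions with quadratic growth are ellipsoids.

### New results

Call a polynomial
$$q(x,t)=\tfrac12x\cdot Bx+\beta\cdot x+\gamma-\delta t$$
*admissible* if $B$ is symmetric, $B\ge0$, $\delta\in\{0,1\}$, and $q<0$ somewhere in $\mathbb R^{n+1}$. Define
$$q_\lambda(x,t)=\min_{z\in\mathbb R^n}\Big(q(z,t)+\frac{|x-z|^2}{4\lambda}\Big),\qquad \rho(\lambda)=\frac{e^{-\delta\lambda}}{\sqrt{\det(I+2\lambda B)}},$$
$$U_q=\int_0^\infty (q_\lambda)_+\,\rho(\lambda)\,d\lambda .$$
We show in Section 4 that $U_q$ is a solution with contact set $\{q\le0\}$.

**Theorem A.** *For an ancient solution $u$ the following are equivalent.*

1. *$\partial_tu\le0$.*
2. *For some $t_0<T$, $\ \liminf_{r\to\infty}r^{-1}\log\big(1+\sup_{B_r}u(\cdot,t_0)\big)=0$.*
3. *Either $u$ is a time-independent quadratic polynomial, or $u=U_q$ for an admissible $q$.*

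The theorem of [EFW] is the case $\partial_tu\equiv0$. If $u$ in Theorem A depends on time, then after a rotation in $x$ and a translation in $(x,t)$ its contact set is given by
$$\sum_{i\le k}b_ix_i^2\le t\quad(0\le k\le n),\qquad\text{or}\qquad \sum_{i\le k}b_ix_i^2\le t+cx_n\quad(0\le k<n),$$
with $b_i,c>0$. So the classical examples and their degenerate versions are the only ones.

Local solutions have locally bounded $D_x^2u$ and $\partial_tu$ [CPS]. Hence Theorem A also identifies all their blow-up limits along moving contact points.

The next two theorems assume neither growth nor monotonicity.

**Theorem B.** *Every ancient solution is jointly convex in $(x,t)$.*

Let $\Gamma(y,s)=(4\pi s)^{-n/2}e^{-|y|^2/4s}$ and
$$P_sf(x,t)=\int_{\mathbb R^n}\Gamma(y,s)f(x-y,t-s)\,dy .$$

**Theorem C.** *The map $u\mapsto h=\lim_{s\to\infty}(P_su-s)$ is a bijection from the ancient solutions that are not nondecreasing in $t$ onto the functions*
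$$h=\tfrac12x\cdot Ax+\ell(x)-(1-\operatorname{tr}A)\,t+\int\big(e^{\xi\cdot x+|\xi|^2t}-1-\xi\cdot x\big)\,d\mu(\xi).\tag{1.1}$$
*Here $A\ge0$ is symmetric with $\operatorname{tr}A<1$, $\ell$ is affine, and $\mu\ge0$ is a measure on $\mathbb R^n\setminus\{0\}$ with $\int|\xi|^2e^{t|\xi|^2}d\mu<\infty$ for all $t<T$. The solutions $U_q$ with $\delta=1$ correspond exactly to $\mu=0$.*

Theorem C shows that condition 2 is sharp: for every $\varepsilon>0$, growth $O(e^{\varepsilon|x|})$ allows an infinite-dimensional family of contact sets (Remark 5.4). The only ancient solutions that we do not parametrize are those with $\partial_tu\ge0$ and $\partial_tu\not\equiv0$. By Theorems A and B they are convex and grow at least exponentially.

We do not assume the main theorem of [EFW]. Our argument for time-independent solutions also removes the compactness hypothesis from [EY].

**Theorem D.** *Let $u(x,y)$ be continuous on $\mathbb R^n\times\mathbb R$ and even in $y$, with $|u|\le C(1+|x|^2+y^2)$. Put $K=\{x:u(x,0)=0\}$ and suppose that*
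$$u(\cdot,0)\ge0,\qquad \Delta u\le0,\qquad \Delta u=0\ \text{ outside }K\times\{0\}.$$
*If $K$ has nonempty interior in $\mathbb R^n$, it is $\mathbb R^n$, a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.*

**Sources of ideas.** The formula for $U_q$ is a form of the classical construction by confocal quadrics. Section 3 uses the Galilean and Appell symmetries of the heat equation. From [EFW] we take the use of the Alt–Caffarelli–Friedman formula to order solutions, and the final sliding argument. Their potential estimates are replaced by a topological argument and a three-ball lemma of the type used by L. Simon.

## 2. Preliminaries

The operators $P_s$ form a semigroup and preserve convexity. We use the following standard facts.

- If $g$ is continuous and $Hg\ge0$ in $\{g>0\}$, then $g_+$ is subcaloric. In particular, $(u-v)_\pm$ are subcaloric for any two solutions $u,v$.
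- Bounded ancient caloric functions are constant.
- A nonnegative caloric function in a slab, continuous up to the initial time, is the Gauss–Weierstrass integral of its initial values (Widder's theorem; see [F1]).

**Lemma 2.1.** *(a) Every ancient solution satisfies*
$$P_su-s=u-\int_0^sP_\sigma\chi_K\,d\sigma,\qquad\text{and hence}\qquad u\le P_su\le u+s.\tag{2.1}$$
*(b) Let $w\ge0$ be continuous and subcaloric on $\mathbb R^n\times[t_0,t_1]\subset D$, and bounded above by a finite sum of ancient solutions. Then $w(x,t)\le P_{t-t_0}w(x,t)$.*

*Proof.* The function
$$F(x,t)=u(x,t)+\int_0^{t-t_0}P_\sigma\chi_{\{u>0\}}(x,t)\,d\sigma$$
is nonnegative and caloric for $t>t_0$, with initial values $u(\cdot,t_0)$. Widder's theorem gives (a).

In (b), $w\le F$ for a sum $F$ of such functions. The nonnegative supercaloric function $F-w$ dominates the Gauss–Weierstrass integral of its initial values, while $F$ equals its own. Subtracting gives the claim. ∎

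## 3. Convexity and growth

### Proof of Theorem B

Fix $k=(e,a)\in\mathbb R^n\times\mathbb R$. For $t<T-|a|$ put
$$w=\big(2u-u(\cdot+k)-u(\cdot-k)\big)_+ .$$
Since $u>0$ wherever $w>0$, the function $w$ is subcaloric. It suffices to show that $w\equiv0$.

**Step 1: $w$ is bounded.** In this step constants depend only on $k$ and $n$. Fix a point $z_0$, let $S$ be large, and translate so that $z_0=(0,S)$. For $0\le t\le S$ set
$$\psi(x)=\frac{e\cdot x}{2S}+\frac{a|x|^2}{4S^2},\qquad d_\pm=1\mp\frac{at}{S^2},\qquad J_\pm=d_\pm^{-n/2}\exp\Big(\frac{\pm\psi(x)+t|e|^2/(4S^2)}{d_\pm}\Big).$$
The function $J_\pm$ is the Gauss–Weierstrass integral of $\exp(\pm\psi)$. Thus it is caloric, and $J_++J_-\ge2$. Define
$$v^\pm(x,t)=J_\pm(x,t)\;u\Big(\frac{x\pm te/S}{d_\pm},\frac t{d_\pm}\Big).$$
For large $S$ these arguments lie in the domain of $u$. In $Hv^\pm$ the terms containing $\nabla u$ cancel, leaving $d_\pm^{-2}J_\pm$ times $Hu$ at the transformed point. Hence $Hv^\pm\le(1+C/S)J_\pm$.

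The function $E=(1+C/S)(J_++J_-)-2$ is nonnegative and caloric. Put
$$g=2u-v^+-v^--tE .$$
Where $g>0$ we have $u>0$, so
$$Hg\ge2-(1+C/S)(J_++J_-)+E=0.$$
Also $g_+\le2u$, and $g=(2-2\cosh\psi)u\le0$ at $t=0$. Lemma 2.1(b) gives $g\le0$.

At $(0,S)$ we have $J_\pm=1+O(1/S)$, and therefore $SE\le C$. Thus
$$2u(z_0)\le(1+C/S)\Big[u\Big(z_0+\frac{k}{1-a/S}\Big)+u\Big(z_0-\frac k{1+a/S}\Big)\Big]+C .$$
This inequality does not depend on the translation. Letting $S\to\infty$ gives $w(z_0)\le C$.

**Step 2: $M:=\sup w$ is zero.** As $s\to\infty$, $P_sw$ increases to a bounded ancient caloric function lying between $w$ and $M$. This function is constant, so it equals $M$. Translate so that the origin is in the domain of $w$. Then $P_s(M-w)(0,0)\to0$, which gives
$$w(rx,r^2t)\to M\quad\text{in }L^1_{\rm loc}(\{t<0\})\quad\text{as }r\to\infty.\tag{3.1}$$

By (2.1), the functions $u_r=r^{-2}u(rx,r^2t)$ are bounded in $L^1_{\rm loc}(\{t<0\})$. Since $0\le Hu_r\le1$, interior estimates bound $u_r$, $D_x^2u_r$ and $\partial_tu_r$ in $L^2_{\rm loc}(\{t<0\})$. Along a subsequence, $u_r\to u_\infty\ge0$ in $L^2_{\rm loc}$.

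With $k_r=(e/r,a/r^2)$, put
$$f_r=r^2\big(2u_r-u_r(\cdot+k_r)-u_r(\cdot-k_r)\big).$$
These functions are bounded in $L^2_{\rm loc}$ and converge to $-\partial_{ee}u_\infty$ in distributions. Moreover $(f_r)_+=w(rx,r^2t)$.

Suppose $M>0$. Then (3.1) gives $f_r\to M$ locally in measure, and hence in $L^1_{\rm loc}$ by the $L^2$ bound. So $\partial_{ee}u_\infty=-M$ in $\mathbb R^n\times(-\infty,0)$. This is impossible for a nonnegative function. ∎

### Equivalence of conditions 1 and 2 in Theorem A

If $\partial_tu\le0$, then $\Delta u\le1$. Convexity gives $0\le D_x^2u\le I$, so condition 2 holds.

Now assume condition 2. We first prove quadratic growth at time $t_0$. The identity
$$\Gamma(x-y,s)^2=e^{|x|^2/2s}\,\Gamma(y,s)\,\Gamma(2x-y,s),$$
the Cauchy–Schwarz inequality and (2.1) give
$$u(x,t_0)^2\le e^{|x|^2/2s}\big(u(0,t_0)+s\big)\big(u(2x,t_0)+s\big).$$
Let $G(r)=r^{-2}\sup_{B_r}u(\cdot,t_0)$. Taking $s=r^2\ge u(0,t_0)$, we obtain
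$$G(r)^2\le14\,G(2r)+4 .$$
If $G(r)>16$ for such an $r$, then $G(2r)/16\ge(G(r)/16)^2$. By iteration $G(2^jr)\ge16\,(G(r)/16)^{2^j}$ for all $j$, which contradicts condition 2. Hence $u(x,t_0)\le C(1+|x|^2)$.

Fix $a>0$, and let $w(x,t)=(u(x,t)-u(x,t-a))_+$ and $M=\sup_Dw\in[0,\infty]$. Convexity in $t$ gives
$$w(x,t)\le\frac{a\,u(x,t_0)}{t_0-t}\le\frac{Ca(1+|x|^2)}{t_0-t}\qquad(t<t_0).$$
By Lemma 2.1(b), $w\le P_sw$. Letting $s\to\infty$ and then taking the supremum over $D$, we get
$$M\le\int\Gamma(y,1)\min\{M,\,Ca|y|^2\}\,dy .$$
The right side is finite, and it is strictly less than $M$ if $M>0$. So $M=0$, which is condition 1. ∎

## 4. The explicit solutions

Let $R_\lambda=(I+2\lambda B)^{-1}$. Carrying out the minimization gives
$$q_\lambda=\tfrac12x\cdot BR_\lambda x+\beta\cdot R_\lambda x-\lambda\,\beta\cdot R_\lambda\beta+\gamma-\delta t.\tag{4.1}$$
Differentiation gives
$$\partial_\lambda q_\lambda=-|\nabla q_\lambda|^2,\qquad \rho'=-(Hq_\lambda)\,\rho.\tag{4.2}$$

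**Lemma 4.1.** *If $q$ is admissible, $U_q$ is a solution on $\mathbb R^{n+1}$ with $\partial_tU_q\le0$ and contact set $\{q\le0\}$.*

*Proof.* The family $q_\lambda$ is nonincreasing in $\lambda$, and $q_0=q$. If $\delta=1$, then $\rho\le e^{-\lambda}$. If $\delta=0$, then $q_\lambda<0$ on any given compact set for large $\lambda$. In both cases the integral converges locally uniformly. It is nonincreasing in $t$ and positive exactly where $q>0$.

For smooth $\varphi:\mathbb R\to\mathbb R$, (4.2) yields
$$\rho\,H[\varphi(q_\lambda)]=-\partial_\lambda[\rho\,\varphi'(q_\lambda)].$$
Integrate in $\lambda$. Let $\varphi(z)\to z_+$, with $\varphi'\to\chi_{(0,\infty)}$ boundedly and pointwise. This gives
$$H\int_{\lambda_1}^{\lambda_2}(q_\lambda)_+\,\rho\,d\lambda=\rho(\lambda_1)\chi_{\{q_{\lambda_1}>0\}}-\rho(\lambda_2)\chi_{\{q_{\lambda_2}>0\}}.\tag{4.3}$$
Take $\lambda_1=0$ and let $\lambda_2\to\infty$. ∎

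In particular, condition 3 of Theorem A implies condition 1. The next lemma lets us prescribe the behaviour at infinity.

**Lemma 4.2.** *Let $a_1,\dots,a_k>0$. There are $b_1,\dots,b_k>0$ with*
$$a_i=\int_0^\infty\frac{b_i}{1+2\lambda b_i}\prod_{j}(1+2\lambda b_j)^{-1/2}\,\omega(\lambda)\,d\lambda\qquad(1\le i\le k)$$
*in each of the following cases:*

- *(a) $\omega=e^{-\lambda}$ and $\sum a_i<1$;*
- *(b) $\omega=1$ and $\sum a_i=1$;*
- *(c) $\omega=\lambda^{-1/2}$.*

*Proof.* Write $b_i=e^{z_i}$ and $Y=\sum b_iZ_i^2$, where the $Z_i$ are independent standard Gaussian variables. Let $\Psi(Y)$ be $\log(1+Y)$, $\log Y$ and $2\sqrt{\pi Y}$ in the three cases. Then $\Psi'(Y)=\int_0^\infty e^{-\lambda Y}\omega\,d\lambda$, so the integral in the statement equals
$$\mathbb E[b_iZ_i^2\Psi'(Y)]=\partial_{z_i}\mathbb E\Psi(Y).$$
It suffices to show that $f(z)=\mathbb E\Psi(Y)-\sum a_iz_i$ attains its minimum.

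Let $z^*=\max z_i$. In the three cases $\mathbb E\Psi(Y)$ is bounded below by $(z^*)_+-C$, by $z^*-C$, and by $ce^{z^*/2}$. Thus $f$ is coercive in cases (a) and (c). In case (b), $f$ is invariant along $(1,\dots,1)$ and coercive on $\{z^*=0\}$. ∎

## 5. Time-dependent solutions

A *weight* is a function $W=Ce^{\varepsilon(t-\beta\cdot x)}$ with $C,\varepsilon>0$ and $\varepsilon|\beta|^2<1$. It satisfies
$$HW=-\eta W,\qquad P_sW=e^{-\eta s}W,\qquad\text{where }\eta=\varepsilon-\varepsilon^2|\beta|^2>0 .$$

We call $h$ a *profile* of an ancient solution $u$ if $P_sh=h+s$ for all $s>0$ and $0\le u-h\le W$ for some weight $W$. In that case $h=\lim_{s\to\infty}(P_su-s)$, $h$ is smooth, and $Hh=1$.

**Lemma 5.1.** *If $f$ is convex on $D$ and not nondecreasing in $t$, then $f+W\ge1$ for some weight $W$. Its exponent $\varepsilon$ can be taken arbitrarily small, with $\beta$ fixed.*

*Proof.* Choose $t_1<t_2$ and $x_0$ with $f(x_0,t_1)>f(x_0,t_2)$. A supporting affine function at $(x_0,t_1)$ has negative time derivative. So $1-f\le c_0+c_1(t-\beta\cdot x)$ with $c_1>0$. For every $\varepsilon>0$, the function $c_0+c_1z$ is bounded above on $\mathbb R$ by a multiple of $e^{\varepsilon z}$. ∎

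**Lemma 5.2.** *An ancient solution that is not nondecreasing in $t$ has a convex profile $h$, and $h(x_0,t)\to+\infty$ as $t\to-\infty$ for some $x_0$. Two ancient solutions with the same profile are equal.*

*Proof.* By Theorem B and Lemma 5.1, $\chi_K\le W$ for a weight $W$. By (2.1), the convex functions $P_su-s$ decrease to
$$h=u-\int_0^\infty P_\sigma\chi_K\,d\sigma,\qquad\text{and}\qquad 0\le u-h\le W/\eta.\tag{5.1}$$
Thus $h$ is convex, and $P_sh=h+s$ by dominated convergence. For some $x_0$ the convex function $u(x_0,\cdot)$ tends to $+\infty$ as $t\to-\infty$. So does $h(x_0,\cdot)$.

If $u_1$ and $u_2$ have the same profile, then $|u_1-u_2|\le W_1+W_2$ for two weights. Lemma 2.1(b) gives $|u_1-u_2|\le P_s(W_1+W_2)\to0$. ∎

**Lemma 5.3.** *The profiles of the solutions $U_q$ with $\delta=1$ are exactly the functions (1.1) with $\mu=0$.*

*Proof.* Let $h_q=\int_0^\infty q_\lambda\,\rho\,d\lambda$. By (4.1), this is a quadratic polynomial with spatial Hessian $A=\int BR_\lambda\,\rho\,d\lambda$ and time derivative $-\int\rho\,d\lambda$. By (4.2), $\operatorname{tr}A+\int\rho\,d\lambda=1$. So $h_q$ has the form (1.1) with $\mu=0$.

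Since $q\ge\beta\cdot x+\gamma-t$, we have $q_\lambda\ge\beta\cdot x+\gamma-t-\lambda|\beta|^2$. For $\varepsilon|\beta|^2<1$ it follows that
$$0\le U_q-h_q=\int_0^\infty(q_\lambda)_-\,\rho\,d\lambda\le\frac1\varepsilon\int_0^\infty e^{\varepsilon(t-\beta\cdot x-\gamma+\lambda|\beta|^2)}e^{-\lambda}\,d\lambda .$$
The right side is a weight, so $h_q$ is the profile of $U_q$.

Conversely, let $A$ and $\ell$ be given. Diagonalize $A$. Choose a diagonal $B$ by Lemma 4.2(a), with $b_i=0$ whenever $a_i=0$. The matrix $\int R_\lambda\,\rho\,d\lambda$ is invertible, so we can choose $\beta$ to produce the linear part of $\ell$. Finally, choose $\gamma$ to produce its constant term. ∎

### Proof that 1 implies 3 when $\partial_tu\not\equiv0$

By Lemma 5.2, $u$ has a convex profile $h$. As a limit of the functions $P_su-s$, it is nonincreasing in $t$. Since $Hh=1$, we get $0\le D_x^2h\le I$.

The entries of $D_x^2h$ are bounded ancient caloric functions. So $D_x^2h$ is a constant matrix $A$, and $\partial_th=\operatorname{tr}A-1$. This constant is negative, because $h(x_0,t)\to+\infty$ as $t\to-\infty$. By Lemma 5.3, $h$ is the profile of some $U_q$. By Lemma 5.2, $u=U_q$. ∎

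### Proof of Theorem C

Write $L_\mu$ for the integral in (1.1). Since $T>0$, we have $\int|\xi|^2d\mu<\infty$. The function $L_\mu$ is smooth, convex and caloric, and $P_sL_\mu=L_\mu$ by Fubini's theorem. By dominated convergence, $D_x^2L_\mu$ and $\partial_tL_\mu$ tend to zero pointwise as $t\to-\infty$.

By Lemma 5.2 the map $u\mapsto h$ is well defined and injective.

*Every profile in its range has the form (1.1).* The function $\Delta h$ is nonnegative, ancient and caloric. By the representation theorem for such functions (Widder; see [LZ]),
$$\Delta h=\int e^{\xi\cdot x+|\xi|^2t}\,d\nu(\xi)$$
for a unique measure $\nu\ge0$ on $\mathbb R^n$. Put $\mu=|\xi|^{-2}\nu$ on $\mathbb R^n\setminus\{0\}$ and $g=h-L_\mu$.

Then $\Delta g=\nu(\{0\})$ and $\partial_tg=\nu(\{0\})-1$. So $D_x^2g$ is independent of $t$, and letting $t\to-\infty$ shows that $D_x^2g\ge0$. Its entries are therefore bounded harmonic functions, so it is a constant matrix $A$. This gives (1.1). Finally $\operatorname{tr}A<1$, since otherwise $\partial_th\ge0$, contrary to Lemma 5.2.

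*Every function (1.1) occurs.* Such an $h$ is convex, satisfies $P_sh=h+s$, and has $\partial_th\to\operatorname{tr}A-1<0$ as $t\to-\infty$. By Lemma 5.1 there is a weight with $h+W\ge1$.

Exhaust $D$ by bounded cylinders. In the $j$-th cylinder let $u_j$ solve the parabolic obstacle problem with the smooth positive initial and boundary data $h+W$ (see [F2, Chapter 1]). Both $h-u_j$ and $(u_j-h-W)_+$ are subcaloric, so
$$h\le u_j\le h+W .$$

By interior $W^{2,1}_p$ estimates, a subsequence converges locally uniformly to some $u\ge0$ in $W^{2,1}_{p,\rm loc}$, with $Hu=1$ in $\{u>0\}$. Since $Hu=0$ almost everywhere on $\{u=0\}$, $u$ is an ancient solution. Its profile is $h$. It is not nondecreasing in $t$, because $u\ge h\to+\infty$ as $t\to-\infty$.

The last assertion of the theorem is Lemma 5.3. ∎

**Remark 5.4 (sharpness).** Let $T=\infty$ and let $\mu$ be supported in a compact subset of $B_{\varepsilon_0}$. Taking a weight with small exponent gives $u(\cdot,t)=O(e^{\varepsilon_0|x|})$.

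If $h<0$ somewhere, then by (5.1) the convex set $K$ has positive measure, and so has interior. If two such solutions have the same contact set, then $u_1-u_2=h_1-h_2$ by (5.1). This function is real analytic and vanishes on $K$, so it is zero. Since $h$ determines $\mu$, different measures give different contact sets.

## 6. Time-independent solutions

We treat two problems together.

- **(O)** $u\ge0$ and $\Delta u=\chi_{\{u>0\}}$ in $\mathbb R^N$, where $N=n$ and $X=x$.
- **(S)** $u$ is as in Theorem D, where $N=n+1$ and $X=(x,y)$. We identify $\mathbb R^n$ with $\{y=0\}$.

In both cases $K=\{x\in\mathbb R^n:u(x)=0\}$, and $(u-v)_\pm$ are subharmonic for any two solutions of the same problem. Taking difference quotients, $(\partial_eu)_\pm$ are subharmonic for $e\in\mathbb R^n$. In (O), Theorem B gives $0\le D^2u\le I$.

Write $f^\alpha(X)=\alpha^2f(X/\alpha)$. We use the following published results.

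**(E1)** If $0\in K$ and $u\not\equiv0$, then along some sequence $\alpha_j\to0$ the functions $u^{\alpha_j}$ converge locally uniformly to a 2-homogeneous solution $p$. In (O), either $p=\frac12(x\cdot e)_+^2$, or $p=\frac12x\cdot Ax$ with $A\ge0$ and $\operatorname{tr}A=1$. In (S), $p=\frac12x\cdot Ax-\frac12(\operatorname{tr}A)y^2$ with $A\ge0$. See [PSU].

**(E2)** The gradient $\nabla_xu$ is continuous. In (S), $\partial_{ee}u\ge-Cr^{-2}\sup_{B_{2r}}|u|$ in $B_r$ for unit vectors $e\in\mathbb R^n$. See [FR].

**(E3)** If $w$ is continuous on $\mathbb R^N$, $w_\pm$ are subharmonic, and $\liminf_{r\to\infty}r^{-1}\sup_{B_r}|w|=0$, then $w\ge0$ or $w\le0$. This follows from the Alt–Caffarelli–Friedman formula; see [EFW, Section 2].

**(E4)** Compact contact sets with interior are ellipsoids, by [FS] for (O) and [EY] for (S). For (O) with $n=2$, the proposition below is due to Sakai [Sa].

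**Proposition 6.1.** *In (O) and (S), a contact set with nonempty interior is one of the sets listed in Theorem D.*

This contains Theorem D, and it completes the proof of Theorem A as follows. Let $u$ solve (O). If the convex set $K$ has empty interior, then $\Delta u=1$, and $u$ is a quadratic polynomial by Liouville's theorem. Otherwise $K=\{q\le0\}$ for an admissible $q$ with $\delta=0$. Then $u-U_q$ is harmonic and vanishes on an open set, so $u=U_q$.

We prove the proposition in six steps.

### Step 1. Reductions

Translate so that $0\in K$, assume $u\not\equiv0$, and take $p$ from (E1).

The function $u$ is convex in $x$ in case (S) as well. Indeed, $w=(2u-u(\cdot+e)-u(\cdot-e))_+$ is subharmonic, and it is bounded by (E2). For $y\ne0$ we have $w(X/\alpha_j)\to0$, because $u^{\alpha_j}\to p$ smoothly there. The mean value inequality gives $w=0$.

So $K$ is convex, which settles $n=1$. By induction on $n$ and (E4), we may assume that $N\ge3$, that $K$ is unbounded, and that $\partial_eu\not\equiv0$ for every $e\in\mathbb R^n\setminus\{0\}$.

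Let $L=\{e\in\mathbb R^n:\partial_ep\equiv0\}$. By convexity, $\nabla_xu^{\alpha_j}\to\nabla_xp$ locally uniformly. So (E3) shows that $\partial_eu$ has a sign for each $e\in L$.

If $\dim L\ge2$, the unit sphere of $L$ is connected. It is covered by the nonempty closed sets $\{e:\partial_eu\ge0\}$ and $\{e:\partial_eu\le0\}$, which must then meet. This is excluded, so $\dim L\le1$. In particular $p$ is a polynomial and $L=\ker A$.

The recession cone of $K$ is nontrivial, and $p$ vanishes on it. After an orthogonal change of the variables $x$, we therefore have
$$A=\operatorname{diag}(a_1,\dots,a_{n-1},0),\quad a_i>0,\qquad \phi:=-\partial_nu\ge0,\quad\phi\not\equiv0 .$$

The set $K$ does not contain the line $\mathbb Re_n$. Otherwise convexity would give $\phi=0$ on $\mathbb R^n$. In (S), odd reflection and Liouville's theorem would then give $\phi\equiv0$ as well. Thus the recession cone of $K$ is $\Sigma=\{se_n:s\ge0\}$. By convexity,
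$$u(-se_n)\ge cs\quad\text{for some }c>0\text{ and all large }s.\tag{6.1}$$

### Step 2. A paraboloid solution with the same limit $p$

Let $q=\frac12x\cdot Bx-x_n$ with $B=\operatorname{diag}(b_1,\dots,b_{n-1},0)$. Take the $b_i$ from Lemma 4.2(b) in case (O), and from Lemma 4.2(c) in case (S). Put $\tilde\rho=\rho$ in (O) and $\tilde\rho=\lambda^{-1/2}\rho$ in (S). Then
$$q_\lambda=\tfrac12x\cdot BR_\lambda x-x_n-\lambda,\qquad A=\int_0^\infty BR_\lambda\,\tilde\rho\,d\lambda .$$

In (O), let $v=U_q$.

In (S), we take a limit of thick solutions, as in [EY]. The functions $Q_\lambda=q_\lambda+y^2/(4\lambda)$ and $\tilde\rho$ satisfy (4.2) in $\mathbb R^{n+1}$. Put
$$v_\varepsilon=\int_\varepsilon^\infty(Q_\lambda)_+\,\tilde\rho\,d\lambda-\tfrac12\tilde\rho(\varepsilon)y^2 .$$
By (4.3), $\Delta v_\varepsilon=-\tilde\rho(\varepsilon)\chi_{\{Q_\varepsilon\le0\}}$. Since $\tilde\rho(\varepsilon)=\int_\varepsilon^\infty(\Delta Q_\lambda)\,\tilde\rho\,d\lambda$, the functions $v_\varepsilon$ converge locally uniformly, as $\varepsilon\to0$, to
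$$v=\int_0^\infty\max\Big\{q_\lambda,-\frac{y^2}{4\lambda}\Big\}\,\tilde\rho\,d\lambda-\tfrac12(\operatorname{tr}A)\,y^2 .$$
So $\Delta v\le0$, with equality outside $\{y=0,\ q\le0\}$. Splitting the integral at $\lambda=1$ gives $-C(1+|X|^2)\le v(x,y)\le v(x,0)$.

In both cases, on $\mathbb R^n$,
$$v=\int_0^\infty(q_\lambda)_+\,\tilde\rho\,d\lambda\le\tfrac12x\cdot Ax+|x|\int_0^{|x|}\tilde\rho\,d\lambda=\tfrac12x\cdot Ax+o(|x|^2).$$
Together with Fatou's lemma, this shows that $v^\alpha\to\frac12x\cdot Ax$ on $\mathbb R^n$ as $\alpha\to0$.

Thus $v$ is a solution whose contact set is the paraboloid $K_v=\{q\le0\}$, and whose limit in (E1) is $p$. It satisfies $\partial_nv\le0$ and (6.1).

### Step 3. A three-ball lemma

Let $F$ be the closed $1$-neighbourhood of $K\cup K_v$ in $\mathbb R^N$. Every compact set disjoint from $\Sigma$ is disjoint from $F/r$ for large $r$.

Let $\mathcal W$ be the class of continuous functions $w\not\equiv0$ such that $|w|$ is subharmonic, $w$ is harmonic outside $F$, and $w=O(|X|^{3/2})$ at infinity. The constant in the last condition may depend on $w$. Put
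$$\|w\|_r=\Big(\frac1{|B_r|}\int_{B_r}w^2\Big)^{1/2}.$$
By subharmonicity, $\|w\|_r$ is nondecreasing in $r$, and $\sup_{B_r}|w|\le C\|w\|_{2r}$.

**Lemma 6.2.** *(a) There is $r_0$ such that for all $w\in\mathcal W$, $r\ge r_0$ and $\kappa\in\{\frac12,\frac74\}$,*
$$\|w\|_{4r}\le2^\kappa\|w\|_{2r}\quad\Longrightarrow\quad\|w\|_{2r}\le2^\kappa\|w\|_r .$$
*(b) If $w_j\in\mathcal W$ and $r_j\to\infty$, then a subsequence of $w_j(r_j\,\cdot)/\|w_j\|_{r_j}$ converges in $L^2_{\rm loc}(\mathbb R^N)$ to a nonzero affine function.*

*Proof.* (a) Suppose this fails along $w_j$ and $r_j\to\infty$, for a fixed $\kappa$. By subharmonicity, the functions $w_j(r_j\,\cdot)/\|w_j\|_{2r_j}$ are locally uniformly bounded in $B_4$. They are harmonic outside $F/r_j$. So a subsequence converges locally uniformly in $B_4\setminus\Sigma$, and hence in $L^2_{\rm loc}(B_4)$.

Since $N\ge3$, the half-line $\Sigma$ is removable for locally bounded harmonic functions. The limit $\hat w$ is therefore harmonic in $B_4$, with
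$$\|\hat w\|_1\le2^{-\kappa},\qquad\|\hat w\|_2=1,\qquad\|\hat w\|_4\le2^\kappa .$$
Expansion in spherical harmonics gives $\|\hat w\|_r^2=\sum_{m\ge0}c_mr^{2m}$ with $c_m\ge0$. Since $\kappa$ is not an integer,
$$2\ge4^{-\kappa}\|\hat w\|_4^2+4^\kappa\|\hat w\|_1^2=\sum_m c_m4^m\big(4^{m-\kappa}+4^{\kappa-m}\big)>2,$$
a contradiction.

(b) Suppose that $\|w\|_{2r}>2^{7/4}\|w\|_r$ for some $w\in\mathcal W$ and $r\ge r_0$. By (a), the same holds at $2r,4r,\dots$, which contradicts $w=O(|X|^{3/2})$. Thus $\|w\|_{2r}\le2^{7/4}\|w\|_r$ for all $r\ge r_0$, and in particular $\|w\|_r>0$.

The compactness argument of (a) now gives an entire harmonic limit with $\|\hat w\|_1=1$ and growth $O(|X|^{7/4})$. Such a function is affine. ∎

### Step 4. A rate of convergence

By convexity in $x$ and quadratic growth, $\phi=O(|X|)$. So $\phi\in\mathcal W$. Its limits in Lemma 6.2(b) are nonnegative and affine, hence constant. Therefore $\|\phi\|_{2r}/\|\phi\|_r\to1$, and
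$$\partial_nu=O(|X|^{1/2}).\tag{6.2}$$

Let $\mathcal C=\{x_n\le-|X|/2,\ |X|\ge r_1\}$, with $r_1$ large. Interior estimates for the harmonic function $\phi$ give $|\partial_nD^2u|\le C|X|^{-3/2}$ in $\mathcal C$. So for $X\in\mathcal C$, the matrices $D^2u(X-se_n)$ converge as $s\to\infty$. Taking $s=1/\alpha_j$ identifies the limit as $D^2p$. It follows that
$$|D^2(u-p)|\le C|X|^{-1/2}\quad\text{in }\mathcal C.$$

Integrating along rays gives $u-p=O(|X|^{3/2})$ in $\mathcal C$. For every large $X$, the point $X-3|X|e_n$ lies in $\mathcal C$. Since $\partial_np=0$, (6.2) then gives
$$u-p=O(|X|^{3/2})\quad\text{in }\mathbb R^N.\tag{6.3}$$

The same argument proves (6.2) and (6.3) for $v$. Set $u^0=v^0=p$. Then $u^\alpha$ and $v^\alpha$ depend continuously on $\alpha\in[0,1]$, in the sense of locally uniform convergence.

### Step 5. Matching

For $\alpha,\alpha'\in[0,1]$ and $\tau\in\mathbb R^{n-1}\times\{0\}\subset\mathbb R^n$, let
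$$w_{\alpha,\alpha',\tau}=u^\alpha-v^{\alpha'}(\cdot+\tau).$$
If $|\tau|\le1$, this function is zero or belongs to $\mathcal W$. This follows from (6.3) and the inclusions $\alpha K\subset K$ and $\alpha'K_v\subset K_v$.

Fix $0\le\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$. For $R$ large, $\theta\in[0,1]$ and $\tau\in[-R,R]^{n-1}$, define
$$\Phi(\theta,\tau)=\int\zeta(X)\,(\nabla_xw_{1-\theta,\theta,\tau})(RX)\,dX\in\mathbb R^n .$$
Integration by parts and (6.3) show that $\Phi$ is continuous and that, uniformly in $(\theta,\tau)$,
$$\Phi(\theta,\tau)=-A\tau+o(R).$$

So for $i<n$, the component $\Phi_i$ has opposite signs on the faces $\tau_i=\pm R$. Also $\Phi_n\le0$ when $\theta=0$ and $\Phi_n\ge0$ when $\theta=1$, because $\partial_nu\le0$, $\partial_nv\le0$ and $\partial_np=0$. By the Poincaré–Miranda theorem, $\Phi$ has a zero $(\theta_R,\tau_R)$. Necessarily $\tau_R=o(R)$.

Let $d=\max\{1,|\tau_R|\}$. The rescaling $w\mapsto w^{1/d}$ divides all three parameters by $d$, and $R/d\to\infty$. We obtain functions $w_j=w_{\alpha_j',\alpha_j'',\tau_j}$ and radii $r_j\to\infty$ such that
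$$|\tau_j|\le1,\qquad\alpha_j'+\alpha_j''+|\tau_j|\ge1,\qquad\int\zeta(X)(\nabla_xw_j)(r_jX)\,dX=0 .$$
Along a subsequence the parameters converge to some $(\alpha,\alpha',\tau)\ne0$. We claim that
$$w:=w_{\alpha,\alpha',\tau}=O(|X|^{1/2}).\tag{6.4}$$

This is clear if infinitely many $w_j$ vanish identically. Otherwise apply Lemma 6.2(b). The affine limit has zero $x$-gradient, and in (S) it is even in $y$. So it is a nonzero constant. Hence $\|w_j\|_{2r_j}\le2^{1/2}\|w_j\|_{r_j}$ for large $j$.

Iterating Lemma 6.2(a) towards smaller radii gives
$$\|w_j\|_r\le C(r/r_0)^{1/2}\|w_j\|_{2r_0}\qquad(2r_0\le r\le r_j).$$
Letting $j\to\infty$ proves (6.4).

If $\alpha=\alpha'=0$, then $\tau\ne0$ and $w$ is a nonconstant affine function. If exactly one of $\alpha,\alpha'$ vanishes, then $|w(-se_n)|\ge cs$ for large $s$, by (6.1) for $u$ or for $v$. Both cases contradict (6.4), so $\alpha,\alpha'>0$.

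After rescaling, $\tilde v=v^{\alpha'/\alpha}(\cdot+\tau/\alpha)$ is a solution whose contact set is a paraboloid, and $u-\tilde v=O(|X|^{1/2})$.

### Step 6. Sliding

Let $\tilde v_\sigma=\tilde v(\cdot-\sigma e_n)$. By (6.2) for $v$, we have $u-\tilde v_\sigma=O(|X|^{1/2})$ for every $\sigma\in\mathbb R$. By (E3), the closed sets $\{\sigma:u\le\tilde v_\sigma\}$ and $\{\sigma:u\ge\tilde v_\sigma\}$ cover $\mathbb R$.

The first set contains all large $\sigma$, since then $\tilde v_\sigma(0)>0=u(0)$. The second contains all very negative $\sigma$, since then $\tilde v_\sigma$ vanishes at a fixed point of $\mathbb R^n\setminus K$.

By connectedness the two sets meet. Thus $u=\tilde v_\sigma$ for some $\sigma$, and $K$ is a paraboloid. This proves Proposition 6.1, and with it Theorems A and D. ∎

## References

- [CPS] L. Caffarelli, A. Petrosyan, H. Shahgholian, *Regularity of a free boundary in parabolic potential theory*, J. Amer. Math. Soc. 17 (2004).
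- [EFW] S. Eberle, A. Figalli, G. S. Weiss, *Complete classification of global solutions to the obstacle problem*, Ann. of Math. 201 (2025); arXiv:2208.03108.
- [EKM] M. Engelstein, I. Kim, S. Munoz, *Regularity of the free boundary for the supercooled Stefan problem in arbitrary dimensions*, arXiv:2512.10136.
- [ESW] S. Eberle, H. Shahgholian, G. S. Weiss, *On global solutions of the obstacle problem*, Duke Math. J. 172 (2023).
- [ESWS] S. Eberle, A. Salib, G. S. Weiss, H. Shahgholian, *ACF almost monotonicity at infinity with applications to perturbed global solutions*, arXiv:2606.31770.
- [EY] S. Eberle, H. Yu, *Compact contact sets of sub-quadratic solutions to the thin obstacle problem*, Adv. Math. 444 (2024), 109635.
- [F1] A. Friedman, *Partial Differential Equations of Parabolic Type*, Prentice-Hall, 1964.
- [F2] A. Friedman, *Variational Principles and Free-Boundary Problems*, Wiley, 1982.
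- [FR] X. Fernández-Real, *The thin obstacle problem: a survey*, Publ. Mat. 66 (2022).
- [FS] A. Friedman, M. Sakai, *A characterization of null quadrature domains in $\mathbb R^N$*, Indiana Univ. Math. J. 35 (1986).
- [Ha] F. S. Ham, *Shape-preserving solutions of the time-dependent diffusion equation*, Quart. Appl. Math. 17 (1959).
- [HC] G. Horvay, J. W. Cahn, *Dendritic and spheroidal growth*, Acta Metall. 9 (1961).
- [Iv] G. P. Ivantsov, *Temperature field around a spheroidal, cylindrical and acicular crystal growing in a supercooled melt*, Dokl. Akad. Nauk SSSR 58 (1947).
- [LZ] F. Lin, Q. S. Zhang, *On ancient solutions of the heat equation*, Comm. Pure Appl. Math. 72 (2019).
- [PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, Amer. Math. Soc., 2012.
- [Sa] M. Sakai, *Null quadrature domains*, J. Analyse Math. 40 (1981).
- [SW] A. Salib, G. S. Weiss, *Classification of global solutions to the obstacle problem in the plane*, arXiv:2403.18879.
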